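\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{rem}{Remark}[section]
\newtheorem{exmpl}{Example}[section]
\numberwithin{equation}{section}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}

\title{Moderate deviations and condensation for Poisson--Voronoi functionals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine where the Gaussian regime ends for the classical functionals of the Poisson--Voronoi tessellation, and what replaces it. For the sum of a continuous $\alpha$-homogeneous size functional over the cells in a window of volume $n$ in $\R^d$, we find the logarithmic asymptotics of the upper tail, from the central limit scale to far beyond the mean. The cost of an excess $t$ is the infimal convolution of the Gaussian cost and of $c\,(t\log t)^{d/(d+\alpha)}$, where $c$ solves an isoperimetric problem for lower-dimensional convex bodies. For the total edge length in the plane, the Gaussian moderate deviation principle holds if and only if $t=o(n^{3/4}\sqrt{\log n})$, and far beyond that scale the cost is $(6\pi)^{1/3}(t\log t)^{2/3}$. The excess is then carried by a growing stack of flat cells which share a single void. For the skeletons of all positive dimensions we obtain the sharp Gaussian range and the order of the tail beyond it. Lower tails are Gaussian on the whole moderate range.
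\end{abstract}

\section{Introduction, main results}

\subsection{Introduction}

Stabilization gives a unified account of the typical fluctuations of geometric functionals of Poisson processes \cite{PY,BY,Pe}. Larger fluctuations are less well understood. Eichelsbacher, Rai\v c and Schreiber \cite{ERS} proved Gaussian moderate deviations for a broad class of such functionals, up to a certain power of the volume. They left the optimal range open. They also expected that further out Gaussian behavior may give way to other phenomena, and named condensation and droplet creation as examples.

The edge length of the Poisson--Voronoi tessellation is one of the oldest examples of the theory \cite{AB}, and it has resisted large deviation methods. In \cite{SY}, a large deviation principle is obtained only for a concave function of the edge length and for input restricted to a lattice. Lower tails are treated in \cite{HJT}, where the upper tail is singled out as requiring a delicate geometric analysis. The condensation theory of \cite{HW} assumes that only boundedly many nearby points can have long edges. As explained there, this excludes Delaunay-type structures, which admit many almost parallel long edges.

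In this paper we resolve the upper tail problem for these functionals, in every dimension. We locate the end of the Gaussian range, including its logarithmic factor. For sums over cells we compute the exact rate at and beyond that point, and we identify the configurations responsible for it.

A single cell conditioned to be large tends to be round \cite{HRS}. A large \emph{sum} arises differently. The process opens one void and places many nuclei along a piece of a $(d-k)$-dimensional plane inside it. Their cells are almost identical $k$-dimensional bodies, and all of them use the same void. The price is the volume of the void plus a logarithmic alignment cost for each nucleus.

The main difficulty is to show that nuclei with wide cells cannot be arranged more cheaply. We prove that, in any configuration, they lie on boundedly many graphs of differences of convex functions. The metric entropy of convex functions then gives the sharp alignment cost (Lemma~\ref{cont}). The passage to differences of convex functions is Zaj\'\i\v cek's device for singular sets \cite{Za}. For $k=1$, the resulting exponent is the one known for random points in convex position \cite{Ba}.

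Our results are logarithmic and concern homogeneous Poisson input. We do not treat the number of vertices. For skeletons of codimension three or more, we do not identify the constant beyond the Gaussian range.

\subsection{Terminology and notation}

Fix $d\ge2$. Let $\eta$ be a Poisson process of unit intensity on $\R^d$ and let $W_n=[0,n^{1/d})^d$. We write $B(y,r)$ for a closed ball, $B^k$ for the unit ball of $\R^k$ and $\omega_k$ for its volume. A bar denotes centering: $\bar X=X-\E X$.

Let $\mathcal K$ be the space of compact convex sets containing the origin, with the Hausdorff metric. For $K\in\mathcal K$, let $h_K$ be its support function and $\rho(K)=\max_{y\in K}|y|$. The \emph{flower} of $K$ (see, e.g., \cite{CDE}) and its volume are
\begin{equation}\label{flower}
 F(K)=\bigcup_{y\in K}B(y,|y|)=\{p:\ |p|^2\le 2h_K(p)\},\qquad
 \Phi(K)=\frac{2^d}{d}\int_{S^{d-1}}h_K(\nu)^d\,\mathrm d\nu .
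\end{equation}
The function $\Phi$ is continuous and $\Phi(K)\ge\omega_d\,\rho(K)^d$.

For $x\in\eta$, let $x+K_x$ be the Voronoi cell with nucleus $x$. Thus $y\in K_x$ if and only if the open ball with center $x+y$ and radius $|y|$ contains no point of $\eta$.

We study $H=H_n=\mu(W_n)$ for two types of random measures $\mu$. Each comes with two exponents $\alpha$ and $q$.

\begin{defn}
(A) \emph{Cell sums.} Let $\ph\colon\mathcal K\to[0,\infty)$ be continuous, with $\ph(rK)=r^\alpha\ph(K)$ for some $\alpha>0$ and all $r>0$. Suppose that $\ph(K)>0$ for some $K$ of dimension less than $d$. Put $\mu=\sum_{x\in\eta}\ph(K_x)\delta_x$ and $q=1$.

(B) \emph{Skeletons.} Let $1\le j\le d-1$ and let $\mu$ be the $j$-dimensional Hausdorff measure on the union of all $j$-faces of the tessellation. Put $\alpha=j$ and $q=\lceil (d-j)/2\rceil$.
\end{defn}

In both cases, define
\begin{equation}\label{theta}
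 \theta=\frac{d}{\alpha+dq}\in(0,1),\qquad t_n^*=n^{1/(2-\theta)}(\log n)^{q\theta/(2-\theta)} .
\end{equation}
To a deviation $t=t_n$ we attach the Gaussian speed $u$ and the condensation speed $v$:
\[
 u=\frac{t^2}{n},\qquad v=\bigl(t(\log t)^q\bigr)^\theta .
\]
We call $t$ \emph{admissible} if $u\to\infty$ and $v=o(n)$. This includes all $t$ with $\sqrt n\ll t=O(n)$. Note that $u=o(v)$ if and only if $t=o(t_n^*)$.

Unless stated otherwise, $c$ and $C$ are positive constants that depend only on $d$ and the functional, and may change from line to line.

\subsection{Known results}

Central limit theorems for Voronoi functionals go back to \cite{AB,He}; see also \cite{PY,Pe}. Full-range moderate deviation principles were obtained in \cite{BESY} for some bounded scores, which do not include ours. The cumulant method of \cite{ERS} reaches $o(n^{1/(2+4\gamma)})$ standard deviations. For radii of stabilization with the tail of a Voronoi cell, it requires $\gamma\ge2$, and so gives at most $o(n^{1/10})$. For the planar edge length, the true range turns out to be $o(n^{1/4}\sqrt{\log n})$.

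Condensation is known for edge counts of random geometric graphs \cite{CH} and for nearest neighbor edge lengths raised to a power greater than $d$ \cite{HW}. The competition between a Gaussian term and a concave term is classical for independent summands with stretched exponential tails \cite{Na,BKLP} and for the Ising droplet \cite{BCK}. Our rate function at the critical scale has the same form as theirs.

Besides standard convex and integral geometry \cite{Sch,SW}, the proofs use three facts.
\begin{itemize}
\item \emph{Bronshtein's theorem} \cite{Br}. For $0<h\le1$, the convex functions on $[0,1]^p$ with supremum norm and Lipschitz constant at most $1$ can be covered by $\exp(C_ph^{-p/2})$ balls of radius $h$ in the supremum norm.
\item \emph{The upper bound theorem} \cite{McM}. A polyhedron in $\R^p$ with $N$ facets has at most $C_pN^{\lfloor p/2\rfloor}$ vertices.
\item \emph{The one-sided G\"artner--Ellis theorem} \cite{PS}. Let $u_n\to\infty$ and $\sigma>0$. If $u_n^{-1}\log\E e^{au_nZ_n}\to\sigma^2a^2/2$ for all $a\ge0$, then $u_n^{-1}\log\P(Z_n\ge y)\to-y^2/(2\sigma^2)$ for all $y>0$.
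\end{itemize}

\subsection{Non-degeneracy of the limiting variance}

The following statement is known in the classical examples. We prove it because the construction behind our lower bounds gives it in all cases at once.

\begin{prop}\label{var}
For both types, $\sigma^2=\lim_{n\to\infty}n^{-1}\Var H_n$ exists, and $0<\sigma^2<\infty$.
\end{prop}

\subsection{Estimates on deviation probabilities}

\begin{theo}\label{range}
Let $H_n$ be of type (A) or (B), and let $t$ be admissible.
\begin{enumerate}
\item[$(1)$] If $t=o(n)$, then $\log\P(\bar H_n\le-t)\sim-t^2/(2\sigma^2n)$.
\item[$(2)$] If $t=o(t_n^*)$, then $\log\P(\bar H_n\ge t)\sim-t^2/(2\sigma^2n)$.
\item[$(3)$] For all large $n$, we have $c\min\{u,v\}\le-\log\P(\bar H_n\ge t)\le C\min\{u,v\}$.
\end{enumerate}
\end{theo}

For cell sums we obtain the exact constant. Here $\theta=d/(d+\alpha)$. For $1\le k\le d-1$, put
\[
 \beta_k=\frac{2k}{d-k},\qquad g_k=\max\{\ph(K):\ K\in\mathcal K,\ \dim K\le k,\ \Phi(K)\le1\},
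\]
and define
\begin{equation}\label{cphi}
 G=\max_{1\le k\le d-1}\frac{g_k}{\beta_k}>0,\qquad c_\ph=G^{-\theta}(1-\theta)^{-(1-\theta)} .
\end{equation}
Our main result is the following.

\begin{theo}\label{exact}
Let $H_n$ be a cell sum and let $t$ be admissible. Then
\[
 -\log\P(\bar H_n\ge t)\ \sim\ \min_{0\le p\le1}\left\{\frac{(1-p)^2t^2}{2\sigma^2n}+c_\ph\,(p\,t\log t)^{d/(d+\alpha)}\right\}.
\]
\end{theo}

\begin{rem}
To read \eqref{cphi}, consider a void of volume $A$ holding $m$ cells that are close to $k$-dimensional bodies, with $m$ of order $A/\log A$. The cost is $A+\beta_km\log A$ and the gain is at most $m\,g_kA^{\alpha/d}$. Minimizing the cost for a gain of $t$ gives $c_\ph(t\log t)^\theta$. A single large cell would cost order $t^{d/\alpha}$, which is much more.
\end{rem}

\subsection{Moderate deviation principles}

We use the usual notion of a large deviation principle (LDP) \cite{DZ}.

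\begin{theo}\label{mdp}
$(1)$ Let $H_n$ be of type (A) or (B), and let $a_n\to\infty$ with $a_n=o(\sqrt n)$. Then $\bar H_n/(a_n\sqrt n)$ satisfies the LDP with speed $a_n^2$ and rate function $z^2/(2\sigma^2)$ if and only if $a_n\sqrt n=o(t_n^*)$.

$(2)$ For a cell sum, $\bar H_n/t_n^*$ satisfies the LDP with speed $(t_n^*)^2/n$. The rate function is $z^2/(2\sigma^2)$ for $z\le0$, and
\begin{equation}\label{rate}
 I(z)=\min_{0\le p\le1}\left\{\frac{(1-p)^2z^2}{2\sigma^2}+c_*(pz)^\theta\right\},\qquad c_*=\frac{c_\ph}{(2-\theta)^{\theta}},
\end{equation}
for $z>0$. Put
\[
 p_c=\frac{2\alpha}{d+2\alpha},\qquad z_c=\left(\frac{2\sigma^2c_*}{p_c^{1-\theta}(2-p_c)}\right)^{1/(2-\theta)} .
\]
For $0<z<z_c$ the only minimizer in \eqref{rate} is $p=0$. For $z>z_c$ there is a unique minimizer $p(z)$, and $p(z)>p_c$.
\end{theo}

So the condensate appears discontinuously, and it carries at least the fraction $p_c$ of the excess from the start. To describe it, let $\mathcal O$ be the set of all $K\in\mathcal K$ such that $\Phi(K)=1$ and, for some $k\le d-1$, $\dim K\le k$ and $\ph(K)=G\beta_k$. This set is compact and non-empty.

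\begin{theo}\label{shape}
Let $H_n$ be a cell sum and let $t$ be admissible, with $t/t_n^*\to z\in(z_c,\infty]$. Put $p=p(z)$, where $p(\infty)=1$, and $A_n=(1-\theta)c_\ph(p\,t\log t)^\theta$. Fix $\delta>0$. Conditionally on $\bar H_n\ge t$, with probability tending to one there is a set $\mathcal M\subseteq\eta\cap W_n$ such that:
\begin{enumerate}
\item[$(1)$] $\bigl|\sum_{x\in\mathcal M}\ph(K_x)-pt\bigr|\le\delta t$;
\item[$(2)$] for each $x\in\mathcal M$, the body $A_n^{-1/d}K_x$ is within distance $\delta$ of $\mathcal O$;
\item[$(3)$] for all $x,x'\in\mathcal M$, the symmetric difference of $x+F(K_x)$ and $x'+F(K_{x'})$ has volume at most $\delta A_n$.
\end{enumerate}
\end{theo}

For small $\delta$, $(1)$ and $(2)$ show that the number of cells in the condensate is of order $A_n/\log t$.

\section{Applications}

\subsection{Intrinsic volumes}

Let $\ph=V_j$ be the $j$-th intrinsic volume, where $1\le j\le d-1$. Then the isoperimetric problem can be solved explicitly.

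\begin{prop}\label{intr}
For $\ph=V_j$,
\begin{equation}\label{Gj}
 G=\max_{j\le k\le d-1}\ \frac{d-k}{2k}\binom kj\frac{\omega_k}{\omega_{k-j}}\,\Phi(B^k)^{-j/d},\qquad
 \Phi(B^k)=\frac{2^{d+1}\pi^{d/2}\,\Gamma(\frac{d+k}2)}{d!\ \Gamma(\frac k2)} .
\end{equation}
The set $\mathcal O$ consists of the centered $k$-dimensional balls with flower volume one, for the maximizing $k$.
\end{prop}

\begin{proof}
For $k<j$ we have $g_k=0$. Let $k\ge j$, let $K\subseteq\R^k$, and write $\langle\cdot\rangle$ for the average over $S^{k-1}$. By \eqref{flower} and Jensen's inequality,
\[
 \Phi(K)=\Phi(B^k)\langle h_K^d\rangle\ge\Phi(B^k)\langle h_K\rangle^d,
\]
with equality only for centered balls. Alexandrov's inequality \cite{Sch} gives $V_j(K)\le V_j(B^k)\langle h_K\rangle^j$. Hence $g_k=V_j(B^k)\Phi(B^k)^{-j/d}$, and $V_j(B^k)=\binom kj\omega_k/\omega_{k-j}$. Finally, for $\nu$ uniform on $S^{d-1}$, the variable $h_{B^k}(\nu)^2$ has the beta law with parameters $k/2$ and $(d-k)/2$. This gives $\Phi(B^k)$.
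\end{proof}

The best dimension $k$ need not be $j$. For $j=2$, the ratio of the terms $k=3$ and $k=2$ in \eqref{Gj} tends to $4/3$ as $d\to\infty$.

\subsection{Edge length and surface area}

\begin{exmpl}
Let $d=2$ and $\ph=V_1$, which is half the perimeter. Then $H_n$ is the total edge length, each edge being shared equally by its two cells. We get $G=(2\pi)^{-1/2}$ and
\[
 -\log\P(\bar H_n\ge t)\sim\min_{0\le p\le1}\left\{\frac{(1-p)^2t^2}{2\sigma^2n}+(6\pi)^{1/3}(p\,t\log t)^{2/3}\right\}.
\]
The transition takes place at $t\sim2\pi^{1/4}\sigma^{3/2}\,n^{3/4}\sqrt{\log n}$. At that point half of the excess moves into a bundle of needle-shaped cells. Their common void is a pair of tangent discs.
\end{exmpl}

\begin{exmpl}
Let $d=3$. The choice $\ph=V_2$ gives the total area of the faces. The choice $\ph=2V_1$ gives the total edge length, because the exterior angles of the three cells along an edge add up to $\pi$. Proposition~\ref{intr} yields:
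\begin{center}
\begin{tabular}{l|c|c|l}
 & $t_n^*$ & cost for $t\gg t_n^*$ & condensate\\ \hline
edge length & $n^{4/5}(\log n)^{3/5}$ & $(\pi/6)^{1/4}(t\log t)^{3/4}$ & needles in two tangent balls\\
face area & $n^{5/7}(\log n)^{3/7}$ & $(1600\pi)^{1/5}(t\log t)^{3/5}$ & discs in a horn torus
\end{tabular}
\end{center}
\end{exmpl}

\subsection{Skeletons of higher codimension}

If $d-j\ge3$, a stack of $m$ cells can produce order $m^q$ large $j$-faces with $q\ge2$, and the Gaussian range shrinks. For the total edge length in $\R^4$, it ends at $n^{9/14}(\log n)^{4/7}$, and the cost beyond it is of order $t^{4/9}(\log t)^{8/9}$.

\section{Proofs of the results}

\subsection{Nuclei of wide cells}

Fix $0<\eps\le1\le\Lambda$. Call a convex set $K\ni0$ \emph{$(k,\ell)$-wide} if it contains vectors $y_1,\dots,y_k$ of norm at most $\Lambda\ell$ which span a parallelotope of $k$-volume at least $(\eps\ell)^k$. The next lemma is deterministic.

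\begin{lemm}\label{cont}
There is $C=C(d,\eps,\Lambda)$ such that the following holds for every cube $Q$ of side $\ell$.
\begin{enumerate}
\item[$(1)$] Let $1\le k\le d-1$ and $m\ge1$. There is a family of at most $e^{Cm}$ Borel subsets of $Q$, each of volume at most $C\ell^dm^{-\beta_k}$, with this property: for every locally finite configuration, some member of the family contains all nuclei $x\in Q$ for which $K_x$ is $(k,\ell)$-wide.
\item[$(2)$] In every configuration, $K_x$ is $(d,\ell)$-wide for at most $C$ nuclei $x\in Q$.
\end{enumerate}
\end{lemm}

\begin{proof}
We may take $Q=[0,1]^d$. A wide cell contains the simplex $\Sigma_x=x+\mathrm{conv}(0,y_1,\dots,y_k)$. For $k=d$, these simplices have disjoint interiors and volume at least $\eps^d/d!$, and they lie in a bounded region. This proves $(2)$.

Let $k<d$. By the Cauchy--Binet formula, the projection of $\Sigma_x$ onto one of the $k$-dimensional coordinate subspaces has volume bounded below. Its diameter is at most $2\Lambda$, so its inradius is bounded below too. Hence, for some $\delta=\delta(d,\eps,\Lambda)>0$, it contains a point $w_0\in\delta\mathbb Z^k$ together with $w_i=w_0+\delta e_i$, $i=1,\dots,k$. Sort the nuclei according to the coordinate subspace and $w_0$. The number of classes is bounded.

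Fix a non-empty class $Y$, and write points as $z=(z',z'')\in\R^{d-k}\times\R^k$ accordingly. For $x\in Y$ and $0\le i\le k$, choose $z_{x,i}\in\Sigma_x$ with $z_{x,i}''=w_i$. Put $a_i(x)=\frac12|x|^2-\langle w_i,x''\rangle$. For $y\in Y$, the inequality $|z_{x,i}-y|\ge|z_{x,i}-x|$ reads
\[
 a_i(y)\ge a_i(x)+\langle z_{x,i}',\,y'-x'\rangle .
\]
Therefore the convex function $\psi_i=\max_{x\in Y}\bigl(a_i(x)+\langle z_{x,i}',\,\cdot-x'\rangle\bigr)$ on $[0,1]^{d-k}$ satisfies $\psi_i(y')=a_i(y)$ for all $y\in Y$. Its supremum norm and Lipschitz constant are at most $C$. Subtracting, we get
\[
 \delta\,y_i''=\psi_0(y')-\psi_i(y')\qquad(y\in Y,\ 1\le i\le k).
\]
Put $h=m^{-2/(d-k)}$. By Bronshtein's theorem, each $\psi_i$ is within $Ch$ of a function $\hat\psi_i$ from a fixed list of size $e^{Cm}$. So $Y$ lies in
\[
 \bigl\{y\in Q:\ |\delta y_i''-\hat\psi_0(y')+\hat\psi_i(y')|\le2Ch\ \text{ for } 1\le i\le k\bigr\}.
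\]
Up to a constant, this set has volume at most $h^k=m^{-\beta_k}$. Taking unions over the classes proves $(1)$.
\end{proof}

\subsection{Decomposition into scales}

Give each point of the support of $\mu$ a radius: $r(x)=\rho(K_x)$ for type (A), and $r(z)=\dist(z,\eta)$ for type (B). For $\ell\in\{1,2,4,\dots\}$, consider the half-open cubes $Q$ of the grid $\ell\mathbb Z^d$ that meet $W_n$. There are at most $Cn$ of them. Below, $\ell$ always denotes the side of $Q$. Put
\[
 Y_Q=\mu\bigl(Q\cap W_n\cap\{\ell/2<r\le\ell\}\bigr),\qquad
 N_Q=\#\{x\in\eta:\ \dist(x,Q)\le\ell,\ \rho(K_x)>\ell/2\},
\]
where the conditions $r>\ell/2$ and $\rho(K_x)>\ell/2$ are dropped for $\ell=1$. Then $H=\sum_QY_Q$.

Only nuclei within distance $2\ell$ of $x$ can affect $K_x\cap B(0,\ell)$. So, for both types, $Y_Q$ is determined by the points of $\eta$ within distance $2\ell$ of $Q$. In particular, the variables $Y_Q$ of one scale split into $\chi=6^d$ classes of independent variables.

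\begin{lemm}\label{tail}
There are constants such that $Y_Q\le C_0\ell^\alpha N_Q^q$, and
\begin{gather}
 \P(N_Q\ge m)\le C\exp\bigl(-c(\ell^d+m\log m)\bigr)\qquad(m\ge1),\label{Ntail}\\
 \E\bigl[Y_Q^2\exp(c_1N_Q\log2\ell)\bigr]\le Ce^{-c\ell^d}.\label{Ymom}
\end{gather}
\end{lemm}

\begin{proof}
For type (A) the first bound is clear, since $\ph(K)\le C\rho(K)^\alpha$. For type (B), all nearest nuclei of a point counted in $Y_Q$ are counted in $N_Q$. So the point lies in the $j$-skeleton of the Voronoi diagram of these $N_Q$ nuclei. Almost every $(d-j)$-flat meets that skeleton in vertices of a power diagram. This diagram is the projection of a polyhedron in $\R^{d-j+1}$ with at most $N_Q$ facets, so it has at most $CN_Q^q$ vertices. The flats meeting $Q$ have measure $C\ell^j$, and Crofton's formula gives the bound.

For $\ell=1$, \eqref{Ntail} is a Poisson tail bound. Let $\ell\ge2$. If $N_Q\ge1$, there is an empty open ball of radius $\ell/2$ within distance $2\ell$ of $Q$. It contains one of a bounded number of fixed cubes of side $c\ell$. Hence $\P(N_Q\ge1)\le Ce^{-c\ell^d}$. This proves \eqref{Ntail} when $m^{1+\beta_1/2}\le\ell^d$, because then $m\log m\le C\ell^d$.

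Otherwise, apply Lemma~\ref{cont} with $k=1$ to a cube of side $3\ell$. A set of volume $V$ contains $m$ Poisson points with probability at most $(eV/m)^m$. So
\[
 \P(N_Q\ge m)\le\bigl(C\ell^dm^{-1-\beta_1}\bigr)^m\le\bigl(Cm^{-\beta_1/2}\bigr)^m\le Ce^{-cm\log m}.
\]
The geometric mean of the two bounds gives \eqref{Ntail}. Finally, $m\log2\ell\le C(\ell^d+m\log m)$ for all $m\ge1$, so \eqref{Ymom} follows for small $c_1$.
\end{proof}

Let $R$ be a large power of two. A \emph{block} is a cube of the grid $R^2\mathbb Z^d$ contained in $W_n$. Call $Q$ a \emph{core cube} if $\ell\le R$ and $Q$ lies in a block, at distance at least $3R$ from its complement. Write
\[
 H=S+T,\qquad S=\sum_{Q\text{ core}}Y_Q=\sum_{P\text{ block}}X_P,
\]
where $X_P$ collects the core cubes in $P$. The $X_P$ are independent and identically distributed. Put $\sigma_R^2=R^{-2d}\Var X_P$, so that $\Var S\sim\sigma_R^2n$.

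For large $n$, there are at most $Cn/R$ non-core cubes of each side $\ell\le R$. Hence, by \eqref{Ymom} and Minkowski's inequality over the scales,
\begin{equation}\label{noncore}
 \sum_{Q\text{ non-core}}\ell\,e^{-c\ell^d}\le\frac{Cn}R,\qquad \Var T\le\frac{Cn}R .
\end{equation}

For a cube $D\subseteq W_n$ of side at least one, let $H^D$ be the sum of the $Y_Q$ with $\dist(Q,D)>2\ell$. It is independent of $\eta\cap D$. By Lemma~\ref{tail},
\begin{equation}\label{far}
 H\ge\mu(D)+H^D,\qquad \E(H-H^D)\le C\vol(D),\qquad \Var H^D\le Cn .
\end{equation}

\subsection{Stacks of cells}

\begin{lemm}\label{stack}
$(1)$ For type (A), let $1\le k\le d-1$, let $K\in\mathcal K$ have dimension at most $k$, and let $\delta>0$. There are a cube $D$ and a constant $c>0$, depending on $k$, $K$ and $\delta$, with the following property. For all $\la\ge1$ and $m=b^{d-k}$, with $b$ a large integer, there is an event determined by $\eta\cap\la D$, of probability at least
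\[
 c\,e^{-(\Phi(K)+\delta)\la^d}\bigl(c\la^dm^{-1-\beta_k}\bigr)^m,
\]
on which $\mu(\la D)\ge(\ph(K)-\delta)\la^\alpha m$.

$(2)$ For type (B), there is a cube $D$ with the following property. For all $\la\ge1$ and all large $m$, there is an event determined by $\eta\cap\la D$, of probability at least $e^{-C\la^d}m^{-Cm}$, on which $\mu(\la D)\ge c\la^\alpha m^q$.
\end{lemm}

\begin{proof}
We describe the configurations for $\la=1$ and then dilate them.

\emph{(1)}: By continuity, we may assume that $K$ is a polytope in a $k$-dimensional subspace $E$, with the origin in its relative interior:
\[
 K=\{y\in E:\ 2\langle y,p_i\rangle\le|p_i|^2\text{ for all }i\},
\]
for finitely many distinct non-zero $p_i\in E$. Let $a>0$ be small. By \eqref{flower}, the points $(1+a)p_i$ lie outside $F(K)$. Choose $a'\in(0,a)$ so small that $V=F(K)+B(0,a')$ has volume at most $\Phi(K)+\delta$, and that $V$ and the balls $B_i=B((1+a)p_i,a')$ are pairwise disjoint. Let $D$ contain all these sets.

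Put $h=a'/(2db)$ and identify $E^\perp$ with $\R^{d-k}$. For $\iota\in\{1,\dots,b\}^{d-k}$, form the \emph{site} of all points whose $E^\perp$-component is within $h/(8\sqrt d)$ of $h\iota$ and whose $E$-component has norm at most $h^2/(16\rho(K))$. For large $b$, the $m$ sites are disjoint subsets of $B(0,a')\subseteq V$. Each has volume $c'h^{d+k}=c''m^{-1-\beta_k}$.

We require exactly one point in each site, no other point in $V$, and at least one point in each $B_i$. After dilation by $\la$, this event has the stated probability.

Let $x$ be a point in a site. For another such point $x'$ and for $y\in K$,
\[
 2\langle y,x'-x\rangle\le h^2/4\le|x'-x|^2 .
\]
All remaining points of $\eta$ lie outside $V\supseteq x+F(K)$. Hence $K\subseteq K_x$.

Now suppose that no coordinate of the index $\iota$ of $x$ equals $1$ or $b$. Let $y=y_E+y_\perp\in K_x$. Choose a signed coordinate direction in which $y_\perp$ has component at least $|y_\perp|/\sqrt d$, and let $x'$ be the point of the adjacent site in that direction. Then
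\[
 \frac{3h}{4\sqrt d}|y_\perp|-\frac{h^2}{8\rho(K)}|y_E|\le\langle y,x'-x\rangle\le\tfrac12|x'-x|^2\le2h^2 .
\]
So $|y_\perp|\le C_Kh(1+|y_E|)$. Using a point of $B_i$ instead of $x'$ gives
\[
 2\langle y_E,p_i\rangle\le|p_i|^2+C_Ka(1+|y|)\qquad\text{for all }i .
\]
Here $C_K$ depends only on $K$. For small $a$, these bounds force $|y|\le C_K$ and then $\dist(y,K)\le C_Ka$. So $\ph(K_x)\ge\ph(K)-\delta/2$ for $(b-2)^{d-k}$ nuclei, which suffices.

\emph{(2)}: We use the moment curve, as in the classical examples of Voronoi diagrams of maximal complexity (see \cite{Kl}). Put $d'=d-j$, $\gamma(s)=(s,s^2,\dots,s^{d'})$ and $s_i=1+i/m$ for $1\le i\le m$. Consider the points $x_i=(0,\gamma(s_i))\in\R^j\times\R^{d'}$.

Let $I\subseteq\{1,\dots,m\}$ be a disjoint union of $q$ pairs $\{i,i+1\}$ and, if $d'$ is even, of $\{1\}$. Then $\#I=d'+1$, and there are at least $cm^q$ such sets. Let $a_I+2\langle w_I,\gamma(s)\rangle$ be the polynomial interpolating $f(s)=|\gamma(s)|^2$ at the $s_i$, $i\in I$. By Newton's formula, $|w_I|\le C$. Since $f^{(d'+1)}\ge(d'+1)!$ on $[1,2]$, the interpolation error at $s_l$, $l\notin I$, is at least
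\[
 \prod_{i\in I}(s_l-s_i)\ge m^{-d'-1}.
\]
Thus, for every $y\in\R^j$, the point $(y,w_I)$ is equidistant from the $x_i$, $i\in I$. Its squared distance to any other $x_l$ is larger by at least $m^{-d'-1}$.

Given $y$, the equidistance conditions form a linear system for the second component. Its entries are bounded and its determinant is a Vandermonde determinant, of modulus at least $m^{-C}$. Move each $x_i$ by at most $m^{-C_1}$, with $C_1$ large. For $|y|\le1$, the system then still has a unique solution $w_I(y)$, which is affine in $y$ and within $m^{-d'-2}$ of $w_I$. For large $m$, the nearest of the $m$ points to $(y,w_I(y))$ are still exactly those indexed by $I$.

Take $D$ large. Require one point in each $B(x_i,m^{-C_1})$ and no other point in $D$. Then each $I$ contributes its own $j$-face, with volume at least $\omega_j$ inside $D$.
\end{proof}

\subsection{Proof of non-degeneracy of the limiting variance}

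\begin{proof}[Proof of Proposition~\ref{var}]
By \eqref{noncore}, $\sqrt{\Var H/n}$ differs from $\sigma_R$ by at most $CR^{-1/2}+o(1)$. Hence the limit $\sigma^2$ exists and is finite, and $\sigma_R\to\sigma$ as $R\to\infty$.

Apply Lemma~\ref{stack} with $\la=1$, for type (A) with $\ph(K)>\delta$. Fix $m$ so large that, by \eqref{far}, $\E[\bar H\mid\eta\cap D]\ge1$ on the event of the lemma. The same holds for every translate of $D$ inside $W_n$, so $\Var\E[H\mid\eta\cap D]\ge c$ for each of them. There are at least $cn$ disjoint translates, and the corresponding conditional expectations are orthogonal projections of $\bar H$ onto mutually orthogonal spaces. Hence $\Var H\ge cn$.
\end{proof}

\subsection{The Gaussian part (proof of Theorem~\ref{range})}

From now on $t$ is admissible, and we put
\[
 s=\min\{u,v\},\qquad\la=v^{1/d},\qquad\text{so that}\quad t=\la^\alpha(v/\log t)^q .
\]
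Note that $\log n=o(v)$, $v=o(t)$ and $\log v\sim\theta\log t$. We use the elementary bound
\begin{equation}\label{mgf}
 \log\E e^{\tau\bar Y}\le\tfrac12\tau^2\,\E\bigl[Y^2e^{\max\{\tau,0\}Y}\bigr]\qquad(Y\ge0).
\end{equation}

Fix $\eps\in(0,1)$ and let $\ell_n$ be the largest power of two not exceeding $\eps\la$. Put $m_n=v/\log v$. Define $Y_Q^*=Y_Q$ if $q=1$, and $Y_Q^*=\min\{Y_Q,C_0\ell^\alpha m_n^q\}$ if $q\ge2$. Let $S^*$ be the sum of the $Y_Q^*$ over the core cubes, and $T^*$ the sum over the non-core cubes with $\ell\le\ell_n$.

By \eqref{Ntail}, a union bound and the Cauchy--Schwarz inequality,
\begin{equation}\label{trunc}
 H\ge S^*+T^*,\qquad\P(H\ne S^*+T^*)\le e^{-c_\eps v},\qquad\E(H-S^*-T^*)\to0 .
\end{equation}

\begin{lemm}\label{gauss}
Fix $R$ and $M\ge1$. Uniformly in $|\tau|\le Mv/t$, we have
\begin{equation}\label{mS}
 \log\E e^{\tau\bar S^*}=\bigl(\tfrac12\sigma_R^2+o(1)\bigr)n\tau^2 .
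\end{equation}
There is $\eps_0(M)>0$ such that, for $\eps\le\eps_0(M)$, large $n$ and the same $\tau$,
\begin{equation}\label{mT}
 \log\E e^{\tau\bar T^*}\le Cn\tau^2/R .
\end{equation}
Both statements remain true if $o(n)$ blocks and any set of non-core cubes are omitted.
\end{lemm}

\begin{proof}
In all cases $Y_Q^*\le C_0\ell^\alpha m_n^{q-1}N_Q$. Therefore
\begin{equation}\label{lin}
 |\tau|Y_Q^*\le CM(\ell/\la)^\alpha(\log\la)\,N_Q .
\end{equation}
For $\ell\le R$ the coefficient of $N_Q$ tends to zero. So the truncated block variables $X_P^*$ satisfy $\E[(X_P^*)^3e^{|\tau|X_P^*}]=O(1)$, and their variance tends to $\Var X_P$. Since $\tau\to0$, Taylor's formula gives \eqref{mS}.

For \eqref{mT}, take the weights $w_\ell=c\bigl((\ell/\la)^{\alpha/2}+\ell^{-1}\bigr)$, with $c$ chosen so that their sum over the dyadic $\ell\le\la$ is at most one. By \eqref{lin},
\[
 \frac{\chi|\tau|}{w_\ell}\,Y_Q^*\le CM(\ell/\la)^{\alpha/2}(\log\la)\,N_Q\le c_1N_Q\log2\ell .
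\]
The last step holds for $\sqrt\la\le\ell\le\eps\la$ if $\eps\le\eps_0(M)$, and for $\ell<\sqrt\la$ if $n$ is large. Apply H\"older's inequality, giving weight $w_\ell/\chi$ to each class of independent variables of side $\ell$. By \eqref{mgf} and \eqref{Ymom},
\[
 \log\E e^{\tau\bar T^*}\le C\tau^2\sum_{Q\text{ non-core}}w_\ell^{-1}e^{-c\ell^d}.
\]
Since $w_\ell^{-1}\le C\ell$, \eqref{noncore} gives \eqref{mT}. Omitting terms does not affect the argument.
\end{proof}

Take $\tau=\pm Ms/t$ in \eqref{mT} and note that $n\tau^2\le M^2s$. For every $\delta>0$ we obtain
\begin{equation}\label{Tsmall}
 \P(|\bar T^*|\ge\delta t)\le2e^{-M\delta s/2}\qquad\text{if }R\ge CM/\delta\text{ and }\eps\le\eps_0(M).
\end{equation}
If $u=O(v)$, then \eqref{mS} holds for $\tau=at/n$ with any fixed $a$. So $\log\P(\bar S^*\ge yt)\sim-y^2u/(2\sigma_R^2)$ for $y>0$. Combine this with \eqref{Tsmall}, choosing first $\delta$ small, then $M$ large, then $R$ large and $\eps$ small. We find that for all $y,\zeta>0$ there are $R$ and $\eps$ such that, for large $n$,
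\begin{equation}\label{G}
 \Bigl|\frac1u\log\P(\bar S^*+\bar T^*\ge yt)+\frac{y^2}{2\sigma^2}\Bigr|\le\zeta\qquad(u=O(v)).
\end{equation}
This too is unaffected by the omissions allowed in Lemma~\ref{gauss}.

\begin{proof}[Proof of Theorem~\ref{range}]
\emph{(2)}: Here $u=o(v)$, so the claim follows from \eqref{trunc} and \eqref{G}.

\emph{(3)}: Fix $R$, $M=1$ and $\eps=\eps_0(1)$. By Lemma~\ref{gauss} and the Cauchy--Schwarz inequality,
\[
 \P(\bar S^*+\bar T^*\ge t/2)\le\exp(-\tau t/2+Cn\tau^2)\qquad(0\le\tau\le v/2t).
\]
Choose $\tau$ to be a small multiple of $s/t$. Together with \eqref{trunc}, this gives $\P(\bar H\ge t)\le e^{-cs}$.

For the opposite bound we may assume that either $u\le v$ for all $n$ or $u\ge v$ for all $n$. In the first case use \eqref{trunc} and \eqref{G}. In the second case apply Lemma~\ref{stack}, with $m$ a large multiple of $v/\log t$. As $v=o(n)$, a translate of $\la D$ fits into $W_n$. With probability at least $e^{-Cv}$ it has $\mu$-measure at least $3t$. By \eqref{far} and Chebyshev's inequality, the independent event $\{H^{\la D}\ge\E H-t\}$ has probability tending to one. So $\P(\bar H\ge t)\ge e^{-Cv}$.

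\emph{(1)}: By the G\"artner--Ellis theorem, it suffices to show that $\log\E e^{\tau\bar H}\sim\sigma^2n\tau^2/2$ when $\tau<0$ and $\tau\to0$. No truncation is needed for negative $\tau$. Taylor's formula gives \eqref{mS} for $S$. H\"older's inequality with weights $c/\ell$, together with \eqref{mgf} and \eqref{noncore}, gives \eqref{mT} for $T$. Applying H\"older's inequality with weights $1-R^{-1/2}$ and $R^{-1/2}$ to $S$ and $T$, and letting $R\to\infty$, we obtain the upper bound.

For the lower bound, let $\E_\tau$ refer to the law with density proportional to $e^{\tau S}$. Let $S_Q$ be the sum of the $X_P$ over the blocks within distance $2\ell$ of $Q$. The other blocks are independent of $(Y_Q,S_Q)$. Also $\E e^{\tau\bar S_Q}\ge1$ and $\tau\bar S_Q\le C_R|\tau|\ell^d$. Hence
\[
 \E_\tau Y_Q\le\E\bigl[Y_Qe^{\tau\bar S_Q}\bigr]\le\E Y_Q+\tau\Cov(Y_Q,S)+\tfrac12\tau^2e^{C_R|\tau|\ell^d}\,\E\bigl[Y_Q\bar S_Q^2\bigr].
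\]
By \eqref{Ymom}, the last expectation is at most $C_Re^{-c\ell^d}$. Summing over the non-core cubes and using \eqref{noncore}, we get
\[
 \E_\tau\bar T\le\tau\Cov(T,S)+C_Rn\tau^2\le\bigl(CR^{-1/2}+o(1)\bigr)n|\tau| .
\]
By Jensen's inequality,
\[
 \log\E e^{\tau\bar H}\ge\log\E e^{\tau\bar S}+\tau\,\E_\tau\bar T\ge\bigl(\tfrac12\sigma_R^2-CR^{-1/2}-o(1)\bigr)n\tau^2 .
\]
Letting $R\to\infty$ completes the proof.
\end{proof}

\subsection{Large cells (proof of Theorem~\ref{exact})}

In this subsection $H$ is a cell sum. Then $S^*=S$ and
\[
 H=S+T^*+L,\qquad L=\sum_{x\in\mathcal L}\ph(K_x),\qquad\mathcal L=\{x\in\eta\cap W_n:\ \rho(K_x)>\ell_n\}.
\]
We first attach a cost to $\mathcal L$, in two parts. Fix $\Lambda\ge e^2$.

\emph{The void.} Consider the cubes of the grid of side $\eps\la/(4\sqrt d)$ that come within distance $2\Lambda\la$ of $W_n$. Let $Z$ be the union of those that contain no point of $\eta$.

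\emph{The alignment.} For $x\in\mathcal L$, choose $y_1,y_2,\ldots\in K_x$ successively, each as far as possible from the linear span of its predecessors. Let $k(x)\in\{1,\dots,d\}$ be the number of steps in which this distance exceeds $\ell_n$. Let $\mathcal L'$ be the set of $x\in\mathcal L$ with $k(x)<d$, and put
\[
 J=\vartheta\sum_{x\in\mathcal L'}\beta_{k(x)},\qquad\vartheta=\log\frac{v}{(\log v)^2}\sim\theta\log t .
\]

Let $\mathcal G$ be the event that the following three conditions hold:
\begin{itemize}
\item $\rho(K_x)\le\Lambda\la$ for all $x\in\eta\cap W_n$;
\item $\vol(Z)\le\Lambda v$;
\item every cube of the grid $\la\mathbb Z^d$ that meets $W_n$ contains at most $\Lambda v$ points.
\end{itemize}
If the second condition fails, some set of $\lceil\Lambda(4\sqrt d/\eps)^d\rceil$ small cubes is empty, and there are only $n^{O(1)}$ such sets. For the other two we use \eqref{Ntail} and the Poisson tail. Since $\log n=o(v)$,
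\begin{equation}\label{Gc}
 \P(\mathcal G^c)\le e^{-c\Lambda v}\quad\text{for large }n,
\end{equation}
with $c$ independent of $\Lambda$ and $\eps$.

The next lemma says that the cost $\vol(Z)+J$ has to be paid in addition to the Gaussian cost.

\begin{lemm}\label{joint}
Fix $\Lambda$, $\eps$, $R$ and $M$. Uniformly in $0\le\tau\le Mv/t$,
\[
 \E\bigl[\exp\bigl(\tau\bar S+\vol(Z)+J\bigr);\,\mathcal G\bigr]\le e^{o(v)}\,\E e^{\tau\bar S}.
\]
Moreover, on $\mathcal G$ the set $\mathcal L\setminus\mathcal L'$ has $O(1)$ elements.
\end{lemm}

\begin{proof}
Work on $\mathcal G$. Let $D$ be the union of the cubes of the grid $\la\mathbb Z^d$ within distance $\la$ of $Z$. It consists of $O(1)$ cubes. Each $x\in\mathcal L$ lies on the boundary of an empty open ball of radius $\ell_n>\eps\la/2$. That ball contains a cube of $Z$, so $x\in D$.

Furthermore, $K_x$ is $(k(x),\la)$-wide with parameters $\eps/2$ and $\Lambda$. Apply Lemma~\ref{cont} with $m=v/\log v$ in each cube of $D$. Part $(2)$ gives the last assertion of the present lemma. By part $(1)$, for each $k<d$ the nuclei of $\mathcal L$ with $k(x)=k$ lie in a set $U_k\subseteq D$ with
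\[
 \vol(U_k)=O\bigl(v\,(v/\log v)^{-\beta_k}\bigr).
\]
The tuple $(Z,U_1,\dots,U_{d-1})$ belongs to a deterministic family of size $n^{O(1)}e^{O(v/\log v)}=e^{o(v)}$.

Fix one member of this family, and put $f=\vartheta\max_k\beta_k\mathbf 1_{U_k}$. Then
\[
 \int(e^f-1)\le\sum_k\vol(U_k)\,e^{\vartheta\beta_k}=\sum_kO\bigl(v(\log v)^{-\beta_k}\bigr)=o(v).
\]
Let $\tilde\eta$ arise from $\eta$ by resampling the points in $D$. It has the law of $\eta$ and is independent of $\eta\cap D$. Nuclei at distance more than $2R$ from $D$ contribute equally to $S(\eta)$ and $S(\tilde\eta)$. On $\mathcal G$ there are $O(v)$ other nuclei of $\eta$ in $W_n$, and each contributes at most $CR^\alpha$. So $S(\eta)\le S(\tilde\eta)+O(v)$.

If the fixed tuple is the one produced by $\eta$, then $\eta\cap Z=\emptyset$ and $J\le\sum_{x\in\eta}f(x)$. Since $\tau\to0$, this tuple contributes at most
\[
 e^{o(v)}\,\E e^{\tau\bar S(\tilde\eta)}\cdot e^{\vol(Z)}\,\E\Bigl[e^{\sum_{x\in\eta}f(x)};\,\eta\cap Z=\emptyset\Bigr]
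 \le e^{o(v)}\,\E e^{\tau\bar S}\,\exp\int(e^f-1)
\]
to the expectation. Summing over the family proves the lemma.
\end{proof}

Put $a=\vol(Z)/v$, $b=J/v$ and $\mathcal G'=\mathcal G\cap\{a+b\le\Lambda\}$. By Lemma~\ref{joint} with $\tau=0$, the bound \eqref{Gc} holds for $\mathcal G'$ as well.

Next we bound the gain in terms of the cost. For fixed $\Lambda$, we write $\Delta$ for any deterministic error satisfying $\lim_{\eps\to0}\limsup_{n\to\infty}|\Delta|=0$. For $x\in\mathcal L'$, let $K_x'$ be the orthogonal projection of $K_x/\la$ onto the span of $y_1,\dots,y_{k(x)}$.

\begin{lemm}\label{gain}
On $\mathcal G'$, every $x\in\mathcal L'$ satisfies
\begin{equation}\label{one}
 \vol\bigl((x+F(K_x))\setminus Z\bigr)\le\Delta v,\qquad\Phi(K_x')\le a+\Delta,\qquad\ph(K_x')\le G\beta_{k(x)}a^{\alpha/d}+\Delta .
\end{equation}
Moreover, $(\la^\alpha/t)\,\#\mathcal L'\le C\Lambda$, and
\begin{equation}\label{chain}
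 \frac Lt\ \le\ \frac{\la^\alpha}{t}\sum_{x\in\mathcal L'}\ph(K_x')+\Delta\ \le\ \frac G\theta\,a^{\alpha/d}\,b+\Delta\ \le\ \Bigl(\frac{a+b}{c_\ph}\Bigr)^{1/\theta}+\Delta .
\end{equation}
\end{lemm}

\begin{proof}
Let $K=K_x$ and suppose that $2h_K(p)-|p|^2>\eps\Lambda\la^2$. Choose $y\in K$ with $\langle p,y\rangle=h_K(p)$. Then
\[
 |y|-|p-y|=\frac{2h_K(p)-|p|^2}{|y|+|p-y|}>\frac{\eps\la}2 .
\]
So the small cube containing $x+p$ lies in an empty ball, and $x+p\in Z$. Any other point of $F(K)$ has the form $r\nu$, with $|\nu|=1$ and $0\le r(2h_K(\nu)-r)\le\eps\Lambda\la^2$. One of the two factors is then at most $\sqrt{\eps\Lambda}\,\la$. These points fill a volume of at most $C\Lambda^d\sqrt\eps\,v$. This is the first bound in \eqref{one}, and it gives $\Phi(K_x/\la)\le a+\Delta$.

By the definition of $k(x)$, the body $K_x'$ is within distance $\eps$ of $K_x/\la$. The functions $\ph$ and $\Phi$ are uniformly continuous on the compact set $\{\rho\le\Lambda\}$. Also $\ph(K_x')\le g_{k(x)}\Phi(K_x')^{\alpha/d}$ and $g_k\le G\beta_k$. This proves the rest of \eqref{one}.

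We have $\la^\alpha/t=(\log t)/v$ and $\#\mathcal L'\le\Lambda v/(\beta_1\vartheta)$, so $(\la^\alpha/t)\,\#\mathcal L'\le C\Lambda$. The $O(1)$ nuclei in $\mathcal L\setminus\mathcal L'$ contribute $O(\la^\alpha)=o(t)$ to $L$. Summing \eqref{one} gives the first two inequalities in \eqref{chain}. The last one follows from \eqref{cphi} and
\begin{equation}\label{amgm}
 a^{\alpha/d}\,b\le\theta(1-\theta)^{\alpha/d}(a+b)^{1/\theta},
\end{equation}
where equality holds only if $a=(1-\theta)(a+b)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{exact}]
Passing to subsequences, we may assume that $u/v\to\kappa\in[0,\infty]$. If $\kappa=0$, the minimum is attained at $p=0$ for large $n$, and Theorem~\ref{range}$(2)$ applies. So let $\kappa>0$. With the convention $\infty\cdot0=0$, we have to show that
\[
 -\frac1v\log\P(\bar H\ge t)\ \to\ I_\kappa:=\min_{0\le p\le1}\Bigl\{\frac{\kappa(1-p)^2}{2\sigma^2}+c_\ph p^\theta\Bigr\}.
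\]
Note that $I_\kappa\le c_\ph$.

\medskip
\emph{Step 1: upper bound on the probability.} Fix $\Lambda\ge c_\ph$ so large that $\P(\mathcal G'^c)\le e^{-(c_\ph+1)v}$ for large $n$. Let $\delta>0$. Since $s$ is of order $v$, we can use \eqref{Tsmall} to choose $M$, and then $R$ and $\eps$, such that for large $n$
\[
 \P(|\bar T^*|\ge\delta t)\le e^{-(c_\ph+1)v},\qquad|\sigma_R-\sigma|\le\delta,
\]
and the total error in \eqref{chain} is at most $\delta$.

Let $\xi$ be the point of $[0,1]$ nearest to $\bar S/t$, and let $w=a+b$. Suppose that $\bar H\ge t$, that $|\bar T^*|<\delta t$ and that $\mathcal G'$ occurs. As $\E L\ge0$, we have $\bar S+L\ge(1-\delta)t$. So, by \eqref{chain},
\begin{equation}\label{constr}
 \xi+(w/c_\ph)^{1/\theta}\ge1-2\delta .
\end{equation}

By Lemma~\ref{joint}, \eqref{mS} and Markov's inequality, for all $\xi_0,w_0\ge0$,
\begin{equation}\label{pair}
 \limsup_{n\to\infty}\frac1v\log\P(\xi\ge\xi_0,\ w\ge w_0,\ \mathcal G')\le-\frac{\kappa\xi_0^2}{2\sigma_R^2}-w_0 .
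\end{equation}
Here we take $\tau=\xi_0t/(\sigma_R^2n)$ if $\kappa<\infty$ or $\xi_0=0$. Otherwise we take $\tau$ to be an arbitrarily large multiple of $v/t$.

By a finite covering, \eqref{pair} yields the large deviation upper bound for $(\xi,w)$ on $\mathcal G'$, for closed subsets of $[0,1]\times[0,\Lambda]$, with rate $\kappa\xi^2/(2\sigma_R^2)+w$. As $\delta\to0$, the infimum of this rate under \eqref{constr} tends to $I_\kappa$. Hence $\limsup v^{-1}\log\P(\bar H\ge t)\le-I_\kappa$.

\medskip
\emph{Step 2: lower bound on the probability.} Let $p>0$ and $\delta>0$. Choose $k$ with $g_k=G\beta_k$. Choose $K$ of dimension at most $k$ with
\[
 \Phi(K)=(1-\theta)c_\ph p^\theta,\qquad\ph(K)=g_k\Phi(K)^{\alpha/d}.
\]
Apply Lemma~\ref{stack}$(1)$ with
\[
 m\sim\frac{\theta c_\ph p^\theta v}{\beta_k\log v}.
\]
Then $m\log(c\,v\,m^{-1-\beta_k})\sim-\theta c_\ph p^\theta v$. By \eqref{cphi}, $\ph(K)\la^\alpha m\sim pt$. Taking the parameter $\delta$ of the lemma small enough, we get a cube $D_n\subseteq W_n$ of volume $O(v)$ and an event determined by $\eta\cap D_n$. For large $n$, this event has probability at least $\exp(-(c_\ph p^\theta+\delta)v)$, and on it $\mu(D_n)\ge(p-\delta)t$.

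Omit from $S$ the blocks that meet $D_n$, and from $T^*$ the cubes within distance $2\ell$ of $D_n$. Call the remaining sums $S'$ and $T'$. They are independent of $\eta\cap D_n$. Only $O(v)=o(n)$ blocks have been omitted, and the mean has changed by $O(v)=o(t)$. Hence
\[
 \bar H\ge\mu(D_n)+\bar S'+\bar T'-o(t).
\]
If $\kappa<\infty$, take $p\in(0,1]$ and apply \eqref{G} to $S'+T'$ with $y=1-p+2\delta$. If $\kappa=\infty$, take $p=1+3\delta$ and note that $\P(\bar S'+\bar T'\ge-\delta t)\to1$ by Chebyshev's inequality. Let $\delta\to0$ and optimize over $p$. In both cases $\liminf v^{-1}\log\P(\bar H\ge t)\ge-I_\kappa$.
\end{proof}

\subsection{Proof of moderate deviations and of the shape of the condensate}

\begin{proof}[Proof of Theorem~\ref{mdp}]
On the real line, the LDP follows from the asymptotics of the two tails, provided that the rate function is continuous and increases strictly to infinity on both sides of zero.

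\emph{(1)}: If $a_n\sqrt n=o(t_n^*)$, use parts $(1)$ and $(2)$ of Theorem~\ref{range}. Otherwise $a_n\sqrt n\ge c't_n^*$ along a subsequence. Along it, Theorem~\ref{range}$(3)$ gives
\[
 \liminf a_n^{-2}\log\P(\bar H\ge za_n\sqrt n)\ge-C'z^\theta\qquad(z\ge1).
\]
For large $z$ this contradicts the Gaussian upper bound.

\emph{(2)}: For $t=zt_n^*$ we have $u=z^2(t_n^*)^2/n$ and $v\sim z^\theta(2-\theta)^{-\theta}(t_n^*)^2/n$. So the LDP follows from Theorems~\ref{range}$(1)$ and \ref{exact}.

Up to a positive factor, the function minimized in \eqref{rate} is
\[
 (1-p)^2+\varrho\,p^\theta,\qquad\varrho=2\sigma^2c_*z^{\theta-2}.
\]
At $p>0$ it is at most its value at $0$ if and only if $p^{1-\theta}(2-p)\ge\varrho$. The left side is maximal exactly at $p=2(1-\theta)/(2-\theta)=p_c$, which identifies $z_c$.

The critical points solve $p^{1-\theta}(1-p)=\varrho\theta/2$. There are at most two, and only the larger can be a local minimum. The larger root increases strictly with $z$ and equals $p_c$ at $z=z_c$. The remaining claims follow.
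\end{proof}

\begin{proof}[Proof of Theorem~\ref{shape}]
Here $u/v\to\kappa\in(0,\infty]$, and $p$ is the unique minimizer in the definition of $I_\kappa$. So $(1-p,\,c_\ph p^\theta)$ is the unique minimizer of $\kappa\xi^2/(2\sigma^2)+w$ under the constraint \eqref{constr} with $\delta=0$.

Return to Step 1 of the proof of Theorem~\ref{exact}. Fix a neighborhood of that minimizer. If $\delta$ is small, the infimum of the rate over the points outside the neighborhood that satisfy \eqref{constr} is strictly larger than $I_\kappa$. The events discarded in Step 1 have rate at least $c_\ph+1>I_\kappa$. By Theorem~\ref{exact}, all these possibilities have conditional probability tending to zero.

The constant $\Lambda$ does not depend on $\delta$. By a diagonal argument, we may therefore let $\delta$ and $\eps$ tend to zero, and $R$ to infinity, slowly with $n$. Then, with conditional probability tending to one, $\mathcal G'$ occurs, all errors $\Delta$ in Lemma~\ref{gain} are $o(1)$, and
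\[
 \bar S/t\le1-p+o(1),\qquad\bar T^*=o(t),\qquad a+b=c_\ph p^\theta+o(1).
\]

It follows that $L/t\ge p-o(1)$. So every term in \eqref{chain} equals $p+o(1)$. By the equality case of \eqref{amgm},
\[
 a=(1-\theta)c_\ph p^\theta+o(1),\qquad\text{that is,}\qquad\vol(Z)\sim A_n .
\]
Consider the deficits $G\beta_{k(x)}a^{\alpha/d}-\ph(K_x')$, $x\in\mathcal L'$. They are at least $-o(1)$ by \eqref{one}, and their sum is $o(t/\la^\alpha)$ by \eqref{chain}. Also $\#\mathcal L'=O(t/\la^\alpha)$. Hence the deficit is $o(1)$, uniformly, on a set $\mathcal M$ that omits only $o(t/\la^\alpha)$ elements of $\mathcal L'$. Each omitted cell contributes $O(\la^\alpha)$. This proves $(1)$.

For $x\in\mathcal M$, the body $a^{-1/d}K_x'$ has dimension at most $k(x)$, flower volume at most $1+o(1)$, and $\ph$-value at least $G\beta_{k(x)}-o(1)$. By compactness and the definition of $G$, its distance to $\mathcal O$ tends to zero uniformly. This proves $(2)$.

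In particular, $\Phi(K_x)=\vol(Z)+o(v)$ for $x\in\mathcal M$. By the first bound in \eqref{one}, each flower $x+F(K_x)$ with $x\in\mathcal M$ then coincides with $Z$ up to volume $o(v)$. This proves $(3)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AB} F.~Avram and D.~Bertsimas. On central limit theorems in geometrical probability. \textit{Ann. Appl. Probab.} \textbf{3} (1993) 1033--1046.

\bibitem{Ba} I.~B\'ar\'any. A note on Sylvester's four-point problem. \textit{Studia Sci. Math. Hungar.} \textbf{38} (2001) 73--77.

\bibitem{BESY} Y.~Baryshnikov, P.~Eichelsbacher, T.~Schreiber and J.~E. Yukich. Moderate deviations for some point measures in geometric probability. \textit{Ann. Inst. Henri Poincar\'e Probab. Stat.} \textbf{44} (2008) 422--446.

\bibitem{BY} Y.~Baryshnikov and J.~E. Yukich. Gaussian limits for random measures in geometric probability. \textit{Ann. Appl. Probab.} \textbf{15} (2005) 213--253.

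\bibitem{BCK} M.~Biskup, L.~Chayes and R.~Koteck\'y. Critical region for droplet formation in the two-dimensional Ising model. \textit{Comm. Math. Phys.} \textbf{242} (2003) 137--183.

\bibitem{Br} E.~M. Bronshtein. $\eps$-entropy of convex sets and functions. \textit{Siberian Math. J.} \textbf{17} (1976) 393--398.

\bibitem{BKLP} F.~Brosset, T.~Klein, A.~Lagnoux and P.~Petit. Probabilistic proofs of large deviation results for sums of semiexponential random variables and explicit rate function at the transition. arXiv:2007.08164.

\bibitem{CDE} P.~Calka, Y.~Demichel and N.~Enriquez. Large planar Poisson--Voronoi cells containing a given convex body. \textit{Ann. H. Lebesgue} \textbf{4} (2021) 711--757.

\bibitem{CH} S.~Chatterjee and M.~Harel. Localization in random geometric graphs with too many edges. \textit{Ann. Probab.} \textbf{48} (2020) 574--621.

\bibitem{DZ} A.~Dembo and O.~Zeitouni. \textit{Large Deviations Techniques and Applications}. Second edition. Springer, New York, 1998.

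\bibitem{ERS} P.~Eichelsbacher, M.~Rai\v c and T.~Schreiber. Moderate deviations for stabilizing functionals in geometric probability. \textit{Ann. Inst. Henri Poincar\'e Probab. Stat.} \textbf{51} (2015) 89--128. arXiv:1010.1665.

\bibitem{He} L.~Heinrich. Normal approximation for some mean-value estimates of absolutely regular tessellations. \textit{Math. Methods Statist.} \textbf{3} (1994) 1--24.

\bibitem{HJT} C.~Hirsch, B.~Jahnel and A.~T\'obi\'as. Lower large deviations for geometric functionals. \textit{Electron. Commun. Probab.} \textbf{25} (2020). arXiv:1910.05993.

\bibitem{HW} C.~Hirsch and D.~Willhalm. Upper large deviations for power-weighted edge lengths in spatial random networks. \textit{Adv. in Appl. Probab.} \textbf{56} (2024). arXiv:2203.02190.

\bibitem{HRS} D.~Hug, M.~Reitzner and R.~Schneider. Large Poisson--Voronoi cells and Crofton cells. \textit{Adv. in Appl. Probab.} \textbf{36} (2004) 667--690.

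\bibitem{Kl} V.~Klee. On the complexity of $d$-dimensional Voronoi diagrams. \textit{Arch. Math.} \textbf{34} (1980) 75--80.

\bibitem{McM} P.~McMullen. The maximum numbers of faces of a convex polytope. \textit{Mathematika} \textbf{17} (1970) 179--184.

\bibitem{Na} A.~V. Nagaev. Integral limit theorems taking large deviations into account when Cram\'er's condition does not hold. I. \textit{Theory Probab. Appl.} \textbf{14} (1969) 51--64.

\bibitem{Pe} M.~D. Penrose. Gaussian limits for random geometric measures. \textit{Electron. J. Probab.} \textbf{12} (2007) 989--1035.

\bibitem{PY} M.~D. Penrose and J.~E. Yukich. Central limit theorems for some graphs in computational geometry. \textit{Ann. Appl. Probab.} \textbf{11} (2001) 1005--1041.

\bibitem{PS} D.~Plachky and J.~Steinebach. A theorem about probabilities of large deviations with an application to queuing theory. \textit{Period. Math. Hungar.} \textbf{6} (1975) 343--345.

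\bibitem{Sch} R.~Schneider. \textit{Convex Bodies: The Brunn--Minkowski Theory}. Second edition. Cambridge University Press, 2014.

\bibitem{SW} R.~Schneider and W.~Weil. \textit{Stochastic and Integral Geometry}. Springer, Berlin, 2008.

\bibitem{SY} T.~Schreiber and J.~E. Yukich. Large deviations for functionals of spatial point processes with applications to random packing and spatial graphs. \textit{Stochastic Process. Appl.} \textbf{115} (2005) 1332--1356.

\bibitem{Za} L.~Zaj\'\i\v cek. On the differentiation of convex functions in finite and infinite dimensional spaces. \textit{Czechoslovak Math. J.} \textbf{29} (1979) 340--348.

\end{thebibliography}

\end{document}
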